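\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks
\begin{document}

\title[Compressible Navier-Stokes equations with unbounded density]{Existence and uniqueness for the heat conductive compressible Navier-Stokes equations with unbounded density and vacuum}
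\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a viscous, heat conductive ideal gas in a bounded domain of $\mathbb R^3$, with zero velocity and temperature on the boundary. Li and Zheng proved local existence and uniqueness for $\rho_0\in W^{1,q}$, $q>3$, $u_0\in H^1_0$, and $\sqrt{\rho_0}\theta_0\in L^2$. We show that the initial density needs neither regularity nor an upper bound. Let $u_0\in H_0^s$ and $\rho_0\theta_0^\alpha\in L^1$, with any scaling-subcritical exponents $s>\frac12$ and $\alpha>\frac32$. A local solution exists if $0\le\rho_0\in L^p$ for a large finite $p$, and it is unique if $\log\|\rho_0\|_{L^q}=o(q)$ as $q\to\infty$. This covers all nonnegative densities in $L^\infty$, $W^{1,3}$, or $BMO$, without smallness or compatibility conditions. Existence rests on the vanishing of the pressure at the wall. For uniqueness we construct, along each particle path and at each length scale, a weight which dominates the accumulated strain and varies slowly with the scale, and we compare two flows in the resulting weighted H\"older norm.
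\end{abstract}

\maketitle

\section{Introduction}
\subsection{The compressible Navier-Stokes equations}
Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain. The density $\rho\ge0$, velocity $u$, and temperature $\theta\ge0$ of a viscous, heat conductive ideal gas obey
\begin{align}
\rho_t+\dive(\rho u)&=0,\label{e1}\\
\rho\dot u-\mu\Delta u-(\mu+\lambda)\nabla\dive u+\nabla P&=0,\label{e2}\\
c_v\rho\dot\theta-\kappa\Delta\theta+P\dive u&=\tfrac\mu2|\nabla u+(\nabla u)^T|^2+\lambda(\dive u)^2.\label{e3}
\end{align}
Here $\dot g=g_t+u\cdot\nabla g$ and $P=R\rho\theta$. The constants $R,c_v,\kappa,\mu$ are positive and $2\mu+3\lambda\ge0$. We impose
\begin{equation}\label{ibc}
(\rho,\rho u,\rho\theta)|_{t=0}=(\rho_0,\rho_0u_0,\rho_0\theta_0),\qquad u|_{\partial\Omega}=0,\quad\theta|_{\partial\Omega}=0 .
\end{equation}

Local solvability for smooth positive densities goes back to Nash \cite{Nash}. Cho--Kim \cite{CK} allowed vacuum, under compatibility conditions on the data. Li--Zheng \cite{LZ} removed these conditions and proved that \eqref{e1}--\eqref{ibc} has a unique local strong solution whenever
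\begin{equation}\label{LZdata}
0\le\rho_0\in W^{1,q},\ \ 3<q<6,\qquad u_0\in H_0^1,\qquad\sqrt{\rho_0}\theta_0\in L^2 .
\end{equation}
For the Cauchy problem, Do--Khai \cite{DK} recently reached critical Besov spaces for the velocity and temperature, with a density perturbation which lies in $B^{3/2}_{2,1}$, or lies in $H^1\cap W^{1,3}$ and is Dini continuous. In all these works the density is bounded and continuous.

For bounded discontinuous densities, solutions of small energy were constructed by Hoff \cite{H97} and Huang--Li \cite{HL}. Fanelli--Mart\'inez-Martini \cite{FM} obtained local existence and uniqueness in the whole space for densities which are uniformly close to a positive constant and have striated regularity. More is known about uniqueness for barotropic flows with bounded initial density: see Hoff \cite{H06}, Danchin--Fanelli--Paicu \cite{DFP}, Danchin--Mucha \cite{DM}, Pescatore--Violini \cite{PV}, and Hong--Peng--Zhu \cite{HPZ}. A no-slip wall is an additional obstacle, since the effective viscous flux has no boundary condition there. Perepelitsa \cite{Per} requires density jumps to fade out at the wall, and Wang \cite{Wang} shows that a jump meeting the wall transversally is incompatible with $\nabla u\in L^1_tL^\infty_x$.

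Our purpose is to solve \eqref{e1}--\eqref{ibc} uniquely when the density has no regularity and is not even bounded, and at the same time to relax the other two assumptions in \eqref{LZdata} to the whole subcritical range.

We write $\|\cdot\|_q$ for the norm of $L^q=L^q(\Omega)$, $\|\cdot\|=\|\cdot\|_2$, and $q'$ for the conjugate exponent. For $\frac12<s\le1$, the space $H_0^s$ is the domain of the power $(-\Delta)^{s/2}$ of the Dirichlet Laplacian. For a function of time, put
$$\av g(t)=\Big(\frac1t\int_{t/2}^tg^2\,dt'\Big)^{1/2}.$$
Solutions are measured by the scale invariant quantities
\begin{align*}
Y(t)&=t^{\frac14}\|(\nabla u,\sqrt\rho\theta)\|+t^{\frac34}\|(\sqrt\rho\dot u,\nabla\theta)\|+t^{\frac54}\|\sqrt\rho\dot\theta\|,\\
Z(t)&=t^{\frac54}\|\nabla\dot u\|+t^{\frac74}\|\nabla\dot\theta\|.
\end{align*}

\begin{definition}\label{def}
A triple $(\rho,u,\theta)$ with $\rho,\theta\ge0$ is a solution to \eqref{e1}--\eqref{ibc} in $\Omega\times(0,T)$ if the following hold.
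\begin{itemize}
\item[(a)] $\rho\in C([0,T];L^1)$, and $\rho\in L^\infty(0,T;L^q)$ for every finite $q$ such that $\rho_0\in L^q$.
\item[(b)] $u,\theta,\dot u,\dot\theta\in L^2(\tau,T;H_0^1)$ for all $\tau>0$, and for some $\delta\in(0,\frac14]$ and some $C$,
\begin{equation}\label{class}
Y(t)+\av Z(t)\le Ct^\delta\qquad\text{for a.e. }t\in(0,T).
\end{equation}
\item[(c)] Equations \eqref{e1}--\eqref{e3} hold, and the initial values in \eqref{ibc} are attained, in the sense of distributions.
\end{itemize}
\end{definition}

\begin{remark}
By (b), $u,\theta\in C((0,T];L^2)$, so the initial condition makes sense. The estimates in \cite{LZ} show that the solutions constructed there satisfy Definition \ref{def} with $\delta=\frac14$.
\end{remark}

Our main result is the following.

\begin{theorem}\label{main}
Let $s\in(\frac12,1]$ and $\alpha>\frac32$. There is a finite $p=p(s,\alpha)$ with the following property. Assume that $\theta_0\ge0$ is measurable and
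$$0\le\rho_0\in L^p,\qquad u_0\in H_0^s,\qquad\rho_0\theta_0^\alpha\in L^1,$$
and let $\Phi_0\ge1+\|\rho_0\|_p+\|u_0\|_{H_0^s}+\|\rho_0\theta_0^\alpha\|_1$.

(i) There is $T_0>0$, depending only on $\Omega,R,c_v,\kappa,\mu,\lambda,s,\alpha$, and $\Phi_0$, such that \eqref{e1}--\eqref{ibc} has a solution in $\Omega\times(0,T_0)$. It satisfies $\|\rho(t)\|_q\le2\|\rho_0\|_q$ for all $1\le q\le\infty$.

(ii) If moreover
\begin{equation}\label{tail}
\lim_{q\to\infty}\frac{\log^+\|\rho_0\|_q}{q}=0,
\end{equation}
then there is at most one solution on any time interval $(0,T)$.
\end{theorem}

\begin{remark}
(i) Condition \eqref{tail} restricts only the distribution function of $\rho_0$: it says that $\exp(A(\log^+\rho_0)^2)\in L^1$ for every $A$. It holds for all bounded densities, such as the indicator function of any measurable subset of $\Omega$. It holds in $BMO$, where $\|\rho_0\|_q\le Cq$, and hence at the endpoint $\rho_0\in W^{1,3}$ of \eqref{LZdata}. It also allows singularities as large as $\exp(|\log|x-x_0||^l)$ with $l<\frac12$.

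(ii) The last two assumptions in \eqref{LZdata} are the case $s=1$, $\alpha=2$. The values $s=\frac12$, $\alpha=\frac32$ are critical for the scaling $(\rho,\ell u,\ell^2\theta)(\ell x,\ell^2t)$.

(iii) We do not treat these critical values, and we have not optimized $p$. We also do not decide whether uniqueness holds when $\rho_0$ belongs only to some finite $L^p$. The condition $\theta|_{\partial\Omega}=0$ is essential to our proof.
\end{remark}

The existence proof uses the time-weighted estimates of material derivatives due to Hoff \cite{H97}, and his effective viscous flux in the form
\begin{equation}\label{dec}
u=k*(\rho\vt)+b,\qquad k(x)=\frac{x}{4\pi|x|^3},\quad\vt=\frac{R\theta}{\nu},\quad\nu=2\mu+\lambda ;
\end{equation}
compare the Lam\'e decomposition of Sun--Wang--Zhang \cite{SWZ}. At a no-slip wall, $b$ is in general no smoother than $u$. Here, however, $P$ vanishes at the wall in the sense of Hardy's inequality, however rough $\rho$ is. This yields $b\in L^1_tW^{2,q}_x$ for some $q>3$, and so a lower bound for $\dive u=\rho\vt+\dive b$.

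Uniqueness is harder, because the velocity need not be Lipschitz and an Osgood argument in the style of Yudovich \cite{Y} tolerates only a roughly logarithmic growth of $\|\rho_0\|_q$. We use three facts. First, the pressure damps the density near each particle, as in the universal bound $\rho\le1/t$ for the model $u=k*\rho$ (see \cite{SV}). Second, along a particle path $x(t)$, the time derivative of $\int\rho(y)\max\{|y-x(t)|,r\}^{-3}dy$ controls the \emph{square} of the strain at scale $r$. Under \eqref{tail}, these two facts give a weight $W(t,r)$ such that $\partial_tW$ dominates the strain while $r\partial_rW$ is as small as we wish. Third, the difference of two flows satisfies a \emph{linear} estimate with respect to a H\"older modulus multiplied by $e^{CW}$.

Several tools are borrowed. The comparison of particle paths, with the density difference in a negative norm, goes back to \cite{H06}, and the use of maximal functions in such comparisons to \cite{CDL}. A pressure correction of the velocity difference and an $L^3$ norm of the displacement also appear in \cite{HPZ}. The extraction of the leading strain is in the spirit of \cite{KS}, and the propagation of a modulus of continuity in that of \cite{KNV}.

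Below, $T\le1$, and $\rho,u,\theta$ are extended by zero outside $\Omega$. Then \eqref{e1} holds in $\mathbb R^3$, and it can be renormalized by the DiPerna--Lions theory \cite{DL}, since $\rho\in L^\infty_tL^2_x$ and $u\in L^1_tH^1_0$.

\section{A priori estimates independent of the upper bound of the density}

We start from the classical local theory; see \cite{CK} and \cite[Proposition 2.1]{LZ}. The compatibility conditions required there hold automatically when $\inf\rho_0>0$.

\begin{proposition}\label{reg}
Let $q\in(3,6]$, $\rho_0\in W^{1,q}$, $\inf\rho_0>0$, $u_0,\theta_0\in H^2\cap H_0^1$, and $\theta_0\ge0$. There is $T_*>0$, controlled from below in terms of $\|1/\rho_0\|_\infty+\|\rho_0\|_{W^{1,q}}+\|(u_0,\theta_0)\|_{H^2}$, and a unique solution with $\rho>0$, $\theta\ge0$, and
\begin{gather*}
\rho\in C([0,T_*];W^{1,q}),\quad\rho_t\in C([0,T_*];L^q),\quad(u_t,\theta_t)\in L^2(0,T_*;H_0^1),\\
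(u,\theta)\in C([0,T_*];H^2\cap H_0^1)\cap L^2(0,T_*;W^{2,q}).
\end{gather*}
\end{proposition}

We call such solutions \emph{regular}. Let $\cL=\nu\nabla\dive-\mu\curl\curl$ be the Lam\'e operator. Its Dirichlet inverse $\cL^{-1}$ maps $W^{-1,q}$ to $W_0^{1,q}$ and $L^q$ to $W^{2,q}$ for $1<q<\infty$. Put $d(x)=\operatorname{dist}(x,\partial\Omega)$ and, for $g$ extended by zero,
$$\cB g=\cL^{-1}\nabla g-\nu^{-1}k*g\quad\text{in }\Omega.$$
By \eqref{e2}, the decomposition \eqref{dec} holds with $b=\cL^{-1}(\rho\dot u)+\cB P$. The next lemma is proved in the Appendix.

\begin{lemma}\label{wall}
For $1<q<\infty$ and $g\in L^q$,
\begin{align}
\|\cB g\|_{W^{2,q}}&\le C\|g/d\|_q,\label{B2}\\
\|\cB g\|_{W^{1,q}}&\le C\sup\Big\{\int_\Omega g\chi\,dx:\ \chi\in C^\infty(\Omega),\ \|\chi\|_{q'}+\|d\nabla\chi\|_{q'}\le1\Big\}.\label{B1}
\end{align}
\end{lemma}

To keep track of powers of $t$, we use the normalized norms
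$$[g]_q=t^{-\frac3{2q}}\|g\|_q,\qquad\tn g=[\sqrt\rho g]_2+\sqrt t\,[\nabla g]_2 .$$
The norms $[\cdot]_q$ obey the H\"older inequality, and $[g]_6\le C\tn g$ for $g\in H_0^1$. We write $A\lesssim B$ if, for each $\ve>0$, one has $A\le Ct^{-\ve}B$ once $p$ is large enough. How large depends only on $\ve$ and on the exponents in the formula, while $C$ may also depend on $p$ and $\sup_t\|\rho\|_p$. Since
$$[\rho^lg]_q\le Ct^{-\frac{3l}{2p}}[g]_{\tilde q},\qquad\tfrac1{\tilde q}=\tfrac1q-\tfrac lp,$$
a bound $[g]_q\lesssim B$ which is valid for all $q$ in an interval $[q_-,q_+)$ passes to $\rho^lg$, for each $l>0$. We use this without comment. By interpolation it gives
\begin{equation}\label{rule}
[\rho^lg]_q\lesssim[\sqrt\rho g]_2+[g]_6,\qquad l\ge\tfrac12,\quad2\le q<6 .
\end{equation}
We also note that $\av g\le t^l$ implies, by dyadic summation, $\int_0^t|g|\le Ct^{1+l}$ if $l>-1$, and $\int_0^tg^2\le Ct^{1+2l}$ if $l>-\frac12$.

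\begin{proposition}\label{ell}
Let $(\rho,u,\theta)$ be a solution in the sense of Definition \ref{def} with $\rho_0\in L^p$. Put $\cG=|\nabla u|+P$ and $\tZ=t^\delta+Z$. For $2\le q<6$,
\begin{gather}
t[\cG]_q+t^{\frac32}[\nabla\theta]_q+t^{\frac12}\|u\|_\infty+t\|\theta\|_\infty\lesssim t^\delta,\label{ell1}\\
t^{\frac32-\frac3{2q}}\|b\|_{W^{2,q}}\lesssim\tZ.\label{ell2}
\end{gather}
Let $q_0=\frac3{1-\delta}$ and $f=1+\|b\|_{W^{2,q_0}}+\|\nabla\theta\|_{q_0}$. If $p$ is large in terms of $\delta$, then
\begin{equation}\label{ell3}
\|b\|_{C^1}+\|\vt\|_{C^\delta}\le Cf,\qquad\av f\le Ct^{\frac\delta4-1},\qquad\|\rho(t)\|_q\le e^{Ct^{\delta/4}}\|\rho_0\|_q\quad(1\le q\le\infty).
\end{equation}
The constants depend on the solution only through \eqref{class} and $\sup_t\|\rho\|_p$.
\end{proposition}

\begin{proof}
By \eqref{rule}, $\|\cG\|\lesssim t^{\delta-1/4}$. If $\frac1n=\frac16+\frac1p$, the $W^{1,n}$ estimate for \eqref{e2} gives
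$$\|\cG\|_n\le C(\|\theta\|_6+\|\sqrt\rho\dot u\|)\le Ct^{\delta-3/4}.$$
Interpolation proves the bound for $\cG$. In the same way \eqref{e3} gives $\|\nabla\theta\|_n\le C(\|\sqrt\rho\dot\theta\|+\|\cG\|_4^2)\lesssim t^{\delta-5/4}$, and the bound for $\nabla\theta$ follows. Morrey's inequality $\|g\|_\infty\le C([g]_6+\sqrt t[\nabla g]_4)$ completes \eqref{ell1}. Next, \eqref{B2} gives
$$\|b\|_{W^{2,q}}\le C(\|\rho\dot u\|_q+\|\rho\,\theta/d\|_q),$$
so \eqref{ell2} follows from \eqref{rule}, \eqref{ell1}, and Hardy's inequality $\|\theta/d\|_q\le C\|\nabla\theta\|_q$. In particular $f\lesssim t^{-1-\delta/2}\tZ$, which gives the bound for $\av f$. Finally, $\dive u\ge-Cf$, and renormalization of \eqref{e1} gives the bound for $\rho$.
\end{proof}

After decreasing $s$ or $\alpha$, which changes $\Phi_0$ by a bounded factor, we may assume
$$\delta_0:=\frac s2-\frac14=1-\frac3{2\alpha}\in\Big(0,\frac14\Big],\qquad\text{and we set}\quad\delta=\frac34\delta_0 .$$
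For a regular solution define
$$\Phi(T)=\sup_{0<t\le T}t^{-\delta}(Y+\av Z)+\frac1{4\Phi_0}\sup_{0\le t\le T}\|\rho\|_p .$$
In the rest of this section, constants depend only on $p$ and on the quantities listed in Theorem \ref{main}(i).

Let $\mathbb S=\mu(\nabla u+(\nabla u)^T)+\lambda\dive u\,I$, $\bT=\mathbb S-PI$, and $H=\bT:\nabla u$. Then \eqref{e2}--\eqref{e3} read
$$\rho\dot u=\dive\bT,\qquad c_v\rho\dot\theta=\kappa\Delta\theta+H.$$
With $Dg=\dot g$ and $D^*g=g_t+\dive(gu)$, we have $D^*(\rho g)=\rho\dot g$ and
$$D^*\partial_jg=\partial_jD^*g-\dive(g\,\partial_ju)=\partial_jDg+\partial_jg\dive u-\partial_ju\cdot\nabla g .$$
Consequently
\begin{equation}\label{comm}
D^*\cL g=\cL Dg+\dive O(|\nabla u||\nabla g|),
\end{equation}
and the same holds for $\Delta$. Applying $D^*$ to the equations therefore gives
\begin{align}
D^*(\rho\dot u)-\cL\dot u&=-R\nabla(\rho\dot\theta)+\dive O(\cG^2),\label{du}\\
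c_vD^*(\rho\dot\theta)-\kappa\Delta\dot\theta&=\dive O(\cG|\nabla\theta|)+O\big(\cG(|\nabla\dot u|+\rho|\dot\theta|+\cG^2)\big).\label{dth}
\end{align}
For regular solutions these identities hold in $L^2_tH^{-1}$ and may be tested with $\dot u$ and $\dot\theta$. We shall repeatedly use that $y'+y_1\le g$, with $y,y_1,g\ge0$, implies
\begin{equation}\label{ode}
y(t)+\int_{t/2}^ty_1\le\inf_{(t/4,t/2)}y+\int_{t/4}^tg .
\end{equation}

\begin{proposition}\label{temp}
If a regular solution satisfies $\Phi(T)\le1$, then on $(0,T]$
$$t^{\frac12}\|\sqrt\rho\theta\|^2+t^{\frac32}\|\nabla\theta\|^2+t^{\frac52}\|\sqrt\rho\dot\theta\|^2+t^{\frac52}\int_{t/2}^t\|\nabla\dot\theta\|^2\lesssim t^{2\delta_0}.$$
\end{proposition}

\begin{proof}
Test \eqref{e3} with $(\theta+\ve)^{\alpha-1}-\ve^{\alpha-1}$ and let $\ve\to0$. With $n=\frac{6\alpha}{2\alpha+1}\in(2,3)$, the Sobolev and Young inequalities and \eqref{ell1} give
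$$\ddt\int_\Omega\rho\theta^\alpha dx+c\|\theta\|_{3\alpha}^\alpha\le C\|\cG\|_n^{2\alpha}\lesssim t^{-1+\alpha(2\delta-\delta_0)}.$$
Since $2\delta>\delta_0$, both $\int\rho\theta^\alpha dx$ and $\int_0^T\|\theta\|_{3\alpha}^\alpha dt$ are bounded. Hence, at some time in $(t/4,t/2)$,
$$\int_\Omega\rho\theta^{3\alpha/p'}dx\le\|\rho\|_p\|\theta\|_{3\alpha}^{3\alpha/p'}\le Ct^{-3}.$$
Interpolating with respect to the measure $\rho\,dx$, we obtain
$$\inf_{(t/4,t/2)}\|\sqrt\rho\theta\|^2\lesssim t^{-\frac{3(2-\alpha)}{2\alpha}}=t^{2\delta_0-\frac12}.$$
Now test \eqref{e3} with $\theta$ and with $\dot\theta$, and \eqref{dth} with $\dot\theta$. By \eqref{rule} and \eqref{ell1},
\begin{align*}
\ddt\|\sqrt\rho\theta\|^2+c\|\nabla\theta\|^2&\le C\|\cG\|^2\|\theta\|_\infty\lesssim t^{3\delta-\frac32},\\
\ddt\|\nabla\theta\|^2+c\|\sqrt\rho\dot\theta\|^2&\le C\|\cG\|_3\|\nabla\theta\|_3^2+C\|\cG\|_{12/5}^2\|\nabla\dot\theta\|\lesssim t^{2\delta-\frac52}\tZ,\\
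\ddt\|\sqrt\rho\dot\theta\|^2+c\|\nabla\dot\theta\|^2&\le C\|\cG\|_4^2\|\nabla\theta\|_4^2+C\|\cG\|_3^2\big(\|\nabla\dot u\|+\|\rho\dot\theta\|+\|\cG\|_4^2\big)^2\lesssim t^{2\delta-\frac72}\tZ^2.
\end{align*}
Apply \eqref{ode} to these three inequalities in turn. The dissipation in each one bounds the infimum needed in the next. Since $\av\tZ\le Ct^\delta$ and $3\delta>2\delta_0$, the conclusion follows.
\end{proof}

\begin{proposition}\label{vel}
Under the same assumption,
$$t^{\frac12}\|\nabla u\|^2+t^{\frac32}\|\sqrt\rho\dot u\|^2+t^{\frac32}\int_{t/2}^t\|\nabla\dot u\|^2\lesssim t^{\delta_0+\delta}.$$
\end{proposition}

\begin{proof}
Fix $\tau\le T$ and put $v=e^{\tau\Delta}u_0$. The H\"older and Sobolev inequalities and the smoothing of the heat semigroup give
$$\|\sqrt{\rho_0}(u_0-v)\|+\sqrt\tau\|(1+\sqrt\rho)\nabla v\|\le C\tau^{\frac s2-\frac3{4p}}.$$
Testing \eqref{e2} with $u-v$ yields
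$$\ddt\|\sqrt\rho(u-v)\|^2+c\|\nabla u\|^2\le C\|(\nabla v,P)\|^2+2\|u\|_\infty\|\sqrt\rho\nabla v\|\|\sqrt\rho(u-v)\|.$$
Here $\int_0^\tau\|u\|_\infty\le C\sqrt\tau$ by \eqref{ell1}, and $\|P\|\lesssim t^{\delta_0-1/4}$ by Proposition \ref{temp} and \eqref{rule}. Integrating over $(0,\tau)$ and renaming $\tau$, we get $\int_0^t\|\nabla u\|^2\lesssim t^{2\delta_0+1/2}$.

Next, test \eqref{e2} and \eqref{du} with $\dot u$. Using Proposition \ref{temp},
\begin{align*}
\ddt\int_\Omega\Big(\frac12\mathbb S:\nabla u-P\dive u\Big)dx+\|\sqrt\rho\dot u\|^2&\le C\|\cG\|_3^3+C\|\sqrt\rho\dot\theta\|\|\sqrt\rho\,\cG\|\lesssim t^{\delta_0+\delta-\frac32},\\
\ddt\|\sqrt\rho\dot u\|^2+c\|\nabla\dot u\|^2&\le C\|\sqrt\rho\dot\theta\|\|\rho^{\frac32}\dot\theta\|+C\|\cG\|_4^4\lesssim t^{\delta_0-\frac52}\tZ.
\end{align*}
The integral of $\mathbb S:\nabla u$ is comparable to $\|\nabla u\|^2$, and $\|P\|\|\nabla u\|\lesssim t^{\delta_0+\delta-1/2}$. Integrating as in \eqref{ode}, twice, completes the proof.
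\end{proof}

\begin{proposition}\label{unif}
There are $p=p(s,\alpha)$ and $T_0$ as in Theorem \ref{main} such that every regular solution with $q=q_0$ extends to $[0,T_0]$ and satisfies $\Phi(T_0)\le1$ and $\|\rho(t)\|_n\le2\|\rho_0\|_n$ for $1\le n\le\infty$.
\end{proposition}

\begin{proof}
By Propositions \ref{ell}--\ref{vel}, we can fix $p$ so that $\Phi(T)\le1$ implies \eqref{ell3} and $Y+\av Z\le Ct^{\delta+\delta_0/16}$. Hence there is $T_0$ such that, for $T\le T_0$, the bound $\Phi(T)\le1$ implies $\|\rho(t)\|_n\le2\|\rho_0\|_n$ and $\Phi(T)\le\frac34$. The function $\Phi$ is continuous, and $\Phi(0+)\le\frac14$ because $\delta<\frac14$. So these bounds hold for all $T\le T_0$ below the maximal existence time $T_{\max}$.

Suppose that $T_{\max}\le T_0$. In this paragraph constants may depend on the solution. The density is bounded, so $\|\dive u\|_\infty\le Cf$ and $1/\rho$ is bounded too. Let $y=e+\|\nabla\rho\|_{q_0}$. Since $P\in W_0^{1,q_0}$, $\|P\|_\infty\le Cf$, and $\|\nabla P\|_{q_0}\le Cfy$, we get from \eqref{dec}
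$$\|\nabla^2u\|_{q_0}\le Cfy,\qquad\|\nabla u\|_\infty\le Cf\log y.$$
For the second bound, split the singular integral at the radius $y^{-1/\delta}$. Differentiating \eqref{e1} now gives $y'\le Cfy\log y$, so $y$ is bounded. The elliptic estimates for \eqref{e2}--\eqref{e3} then bound $\|(u,\theta)\|_{H^2}$ on $[T_{\max}/2,T_{\max})$. By Proposition \ref{reg} the solution continues past $T_{\max}$, a contradiction.
\end{proof}

\section{An existence result for unbounded densities}

\begin{proposition}\label{exist}
Assertion (i) of Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
\textbf{Step 1. Approximation of the data.} Choose $0\le\theta_{0n}\in C_c^\infty(\Omega)$ with $\int\rho_0|\theta_{0n}-\theta_0|^\alpha dx\to0$, and let $u_{0n}=e^{\Delta/n}u_0$. Let $\rho_{0n}=j_{\ve_n}*\rho_0+\ve_n$, where $j_\ve$ is a mollifier and $\ve_n\to0$ so fast that $\|\rho_{0n}-\rho_0\|_p(1+\|\theta_{0n}\|_\infty^2)\to0$. Then $(\rho_{0n}u_{0n},\rho_{0n}\theta_{0n})\to(\rho_0u_0,\rho_0\theta_0)$ in $L^1$. For large $n$, Proposition \ref{unif}, with $2\Phi_0$ in place of $\Phi_0$, gives regular solutions on a common interval $[0,T_0]$. They satisfy \eqref{class} and Proposition \ref{ell} uniformly in $n$.

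\textbf{Step 2. Compactness.} For each $\tau>0$, the functions $u_n,\theta_n$ are bounded in $L^\infty(\tau,T_0;W^{1,4})\cap H^1(\tau,T_0;L^2)$. By \eqref{ell3}, $b_n$ is bounded in $L^{1+\delta/4}(0,T_0;W^{2,q_0})$. By the Aubin--Lions lemma and \eqref{e1}, along a subsequence,
\begin{gather*}
(u_n,\theta_n)\to(u,\theta)\ \text{ in }C([\tau,T_0]\times\overline\Omega),\qquad b_n\rightharpoonup b\ \text{ in }L^{1+\delta/4}(0,T_0;W^{2,q_0}),\\
\rho_n\to\rho\ \text{ in }C_w([0,T_0];L^p)\cap C([0,T_0];(W^{1,q_0})^*).
\end{gather*}
The limit satisfies \eqref{e1} and \eqref{dec}, and $\rho\in C([0,T_0];L^1)$ by \cite{DL}. Following Lions \cite{Lions}, consider the identity
$$\int_\Omega\rho_n\log\rho_n(t)\,dx+\int_0^t\!\!\int_\Omega\big(\vt_n\rho_n^2+\rho_n\dive b_n\big)dx\,dt'=\int_\Omega\rho_{0n}\log\rho_{0n}\,dx .$$
By renormalization, the limit satisfies the same identity. The term containing $\dive b_n$ converges, and the term containing $\vt_n\rho_n^2$ is lower semicontinuous. Thus $\limsup\int\rho_n\log\rho_n(t)\le\int\rho\log\rho(t)$. Strict convexity gives $\rho_n(t)\to\rho(t)$ in $L^1$, hence in $L^2$, for every $t$.

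It follows that $k*(\rho_n\vt_n)$ converges in $L^2(\tau,T_0;H^1)$. The fields $b_n=u_n-k*(\rho_n\vt_n)$ converge in $L^2(\tau,T_0;L^2)$ and are bounded in $L^2(\tau,T_0;H^2)$. Therefore $\nabla u_n\to\nabla u$ in $L^2(\tau,T_0;L^2)$.

\textbf{Step 3. Passage to the limit.} We also have $(\dot u_n,\dot\theta_n)\rightharpoonup(\dot u,\dot\theta)$ in $L^2(\tau,T_0;H_0^1)$. So \eqref{e2}--\eqref{e3} hold in the limit, and \eqref{class} and the density bounds follow by lower semicontinuity. Finally,
$$\|\bT_n\|_1+\|\nabla\theta_n\|_1+\|H_n\|_1+\|\rho_n|u_n|^2\|_1+\|\rho_n\theta_nu_n\|_1\le Ct^{-3/4}.$$
By the conservative form of the equations, the pairings of $\rho_nu_n$ and $\rho_n\theta_n$ with a fixed test function differ from their initial values by at most $Ct^{1/4}$. Letting $n\to\infty$ gives the initial condition.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section we assume \eqref{tail}. Every solution then has $\rho\in L^\infty(0,T;L^p)$ for all finite $p$, so $A\lesssim B$ means that $A\le C_\ve t^{-\ve}B$ for every $\ve>0$. Constants may depend on the solutions. With $\delta$ as in \eqref{class}, set
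$$\beta=\frac\delta8,\qquad\gamma=\frac12-\beta,\qquad q_1=\frac3{1-\gamma}\in(3,6),\qquad r_0=\operatorname{diam}\Omega .$$

\subsection{Lagrangian coordinates and a weight along trajectories}
The matrix $\nabla k(y)=(4\pi)^{-1}(|y|^{-3}I-3|y|^{-5}y\otimes y)$ is even and trace free. For $g$ supported in $\overline\Omega$, define
$$S_r[g](x)=\int_{|y-x|>r}\nabla k(x-y)g(y)\,dy,\qquad A_r[g](x)=\sup_{\ell\ge r}\ell^{-\beta}\|g\|_{L^{3/\beta}(B(x,\ell))}.$$
Both are bounded by $Cr^{-\beta}\|g\|_{3/\beta}$. Moreover, if $|x-x'|\le r$, then
\begin{gather}
A_\ell[g]\le\max\{1,(r/\ell)^\beta\}A_r[g],\qquad A_r[g](x')\le2A_r[g](x),\label{Aprop}\\
|k*g(x')-k*g(x)-S_r[g](x)(x'-x)|\le CrA_r[g](x).\label{taylor}
\end{gather}
To see \eqref{taylor}, use the H\"older inequality for each term on $B(x,2r)$, and the bound $Cr^2|x-y|^{-4}$ for the Taylor remainder outside this ball.

Consider one solution, and put
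$$\Lambda(t,x,r)=|S_r[\rho\vt](x)|+A_r[\rho\vt](x)+f(t).$$
Since $|\vt(y)-\vt(x)|\le Cf|y-x|^\delta$ and $\delta>\beta$, the function $g=\rho(\vt-\vt(x))$ satisfies $|S_r[g](x)|+A_r[g](x)\le Cf$. So \eqref{dec} and \eqref{taylor} give, for $x,y\in\overline\Omega$ and $|y-x|\le r\le r_0$,
\begin{gather}
u(y)-u(x)=\vt(x)S_r[\rho](x)(y-x)+O\big(r\vt(x)A_r[\rho](x)+rf\big),\label{exp}\\
|u(y)-u(x)|\le C_0r\Lambda(t,x,r),\label{lip}\\
\Lambda(t,x,r)\le\vt(x)\big(|S_r[\rho]|+A_r[\rho]\big)(x)+Cf\le C\vt(x)r^{-\beta}+Cf.\label{Lam}
\end{gather}
A \emph{trajectory} is an absolutely continuous curve $x:[0,T]\to\overline\Omega$ with $\dot x=u(t,x)$. Since $u\in L^1(0,T;C(\overline\Omega))$ vanishes on $\partial\Omega$, Peano's theorem gives at least one trajectory through each point of space-time. Along a trajectory we set
$$\sigma(t)=\int_0^t\vt(t',x(t'))\,dt',\qquad F(t)=\int_0^tf\,dt'.$$

\begin{proposition}\label{decay}
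For every trajectory and all $t,r$, one has $\sigma(t)A_r[\rho(t)](x(t))\le C$.
\end{proposition}

\begin{proof}
Let $\ell=\max\{|y-x(t)|,\ve\}$, and let $D$ act in the variables $(t,y)$. By \eqref{lip}, \eqref{Lam}, and the H\"older continuity of $\vt$,
$$\dot\sigma+|D\ell^\delta|\le C\big(\vt(x(t))+f\ell^\delta\big)\le C_1\big(\vt(y)+f\ell^\delta\big).$$
Hence $\psi=\sigma-e^{C_1F}\ell^\delta$ satisfies $D\psi\le C_2\vt$, with $C_2=C_1e^{C_1F(T)}$. Let $M(t)=C_2\exp\int_0^t\|\dive b\|_\infty$. Then
$$D^*(\rho\psi-M)=\rho D\psi-M'-M(\rho\vt+\dive b)\le0,$$
and $\rho\psi-M\le0$ at $t=0$. Renormalization gives $\ddt\int_\Omega(\rho\psi-M)_+dy\le0$, so $\rho\psi\le M$. Letting $\ve\to0$,
$$\sigma(t)\rho(t,y)\le C+C|y-x(t)|^\delta\rho(t,y).$$
Since $\delta>\beta$, the conclusion follows.
\end{proof}

The next proposition is the only place where the rate in \eqref{tail} is used.

\begin{proposition}\label{weight}
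Let $\eta\in(0,1)$. To each trajectory one can associate a function $W(t,r)\ge0$ on $[0,T]\times(0,r_0]$ so that the following hold, with constants independent of the trajectory.

(i) $\partial_tW\ge\Lambda(t,x(t),r)$, $\ |r\partial_rW|\le\eta$, and $W(t,r_0)\le C_\eta$.

(ii) Distinct trajectories never meet. They form a flow $X(t,\cdot)$ of homeomorphisms of $\overline\Omega$, with $X(0,a)=a$, and for all $t,t'\in[0,T]$,
\begin{equation}\label{holder}
|X(t,a)-X(t,a')|\le C|X(t',a)-X(t',a')|^{1-\beta}.
\end{equation}

(iii) There is $r_\eta>0$ such that the weights $W,W'$ of two trajectories $x,x'$ satisfy $|W(t,r)-W'(t,r)|\le\eta$ whenever $|x(t)-x'(t)|\le r\le r_\eta$.
\end{proposition}

\begin{proof}
It suffices to obtain the bounds with $C\eta$ in place of $\eta$, where $C$ is independent of $\eta$.

(i) By the H\"older inequality, \eqref{ell3}, and \eqref{tail}, we have $A_r[\rho]\le C_\eta r^{-3/q}e^{\eta^2q/100}$ for all $q\ge3/\beta$. Take $q=3/\beta+20\eta^{-1}\sqrt{\log(r_0/r)}$. If $z_0\ge\eta^{-2}$ is large enough, this gives
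$$A_r[\rho]\le K:=e^{\eta\sqrt z},\qquad z:=z_0+\log(r_0/r).$$
From now on $\vt$, $S_r=S_r[\rho]$, and $A_r=A_r[\rho]$ are evaluated at $x=x(t)$. Put
$$m=\sigma+\frac1K,\qquad E(t,r)=\int\frac{\rho(t,y)}{\max\{|y-x|,r\}^3}\,dy .$$
Proposition \ref{decay} gives $mA_r\le C$. Summing over dyadic shells, and differentiating in $r$, we find
\begin{equation}\label{Eb}
0\le mE\le Cz,\qquad m|r\partial_rE|\le C .
\end{equation}
By \eqref{e1},
$$\partial_tE=-3\int_{|y-x|>r}\rho(y)\frac{(y-x)\cdot(u(y)-u(x))}{|y-x|^5}\,dy .$$
Insert \eqref{exp} at the scale $\ell=|y-x|$. Since $A_\ell\le A_r$, the remainder contributes at most $C(\vt A_r+f)E$. Since $S_\ell$ is trace free, the main term is
$$4\pi\vt\int_{|y-x|>r}S_{|y-x|}:\nabla k(x-y)\,\rho(y)\,dy=-4\pi\vt\int_r^\infty S_\ell:\partial_\ell S_\ell\,d\ell=2\pi\vt|S_r|^2 .$$
As $m$ is nondecreasing in $t$, we arrive at
\begin{equation}\label{key}
\partial_t(mE)\ge2\pi\vt m|S_r|^2-C_3z\Big(\frac\vt m+f\Big).
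\end{equation}
Define
$$W=C_4\Big(\frac{mE}{\sqrt z}+(C_3+1)\sqrt z\,\big(\log(1+K\sigma)+F\big)\Big).$$
Since $\partial_t\log(1+K\sigma)=\vt/m$ and $z\ge1$, inequality \eqref{key} gives
$$C_4^{-1}\partial_tW\ge\frac{\vt m|S_r|^2}{\sqrt z}+\sqrt z\Big(\frac\vt m+f\Big)\ge\vt|S_r|+\frac12\Big(\frac\vt m+f\Big).$$
By \eqref{Lam} and $A_r\le C/m$, we have $\partial_tW\ge\Lambda$ for a suitable $C_4$ independent of $\eta$. Next,
$$|r\partial_r\log m|+|r\partial_r\log(1+K\sigma)|\le\frac\eta{\sqrt z},\qquad\log(1+K\sigma)\le\eta\sqrt z+C.$$
Together with \eqref{Eb}, these give $|r\partial_rW|\le C(\eta+z^{-1/2})\le C\eta$ and $W(t,r_0)\le C_\eta$.

Locally uniformly in $r>0$, both $\partial_tW$ and $\Lambda$ are bounded by a multiple of $f(t)$, and $\Lambda$ is continuous in $r$. Thus, for any positive absolutely continuous $r(t)$, the function $W(t,r(t))$ is absolutely continuous, and (i) implies
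\begin{equation}\label{chain}
\ddt W(t,r(t))\ge\Lambda(t,x(t),r(t))-\eta\frac{|\dot r|}r .
\end{equation}

(ii) Suppose that the distance $r(t)$ between two trajectories is positive on $[t_1,t_2]$. By \eqref{lip}, $|\dot r|/r\le C_0\Lambda$. For $2C_0\eta\le1$, \eqref{chain} then gives $|\dot r|/r\le2C_0\ddt W(t,r(t))$. Hence
$$\Big|\log\frac{r(t_2)}{r(t_1)}\Big|\le2C_0W(t_2,r(t_2))\le2C_0\eta\log\frac{r_0}{r(t_2)}+C_\eta .$$
For small $\eta$, this prevents $r$ from tending to zero in either direction of time, and it proves \eqref{holder}.

(iii) The kernels of $E$ and $E'$ differ by at most $Cr\max\{|y-x|,r\}^{-4}$, so $m|E-E'|\le C$. Also $E'\le CKz$, and by \eqref{holder},
$$|\sigma-\sigma'|\le C\int_0^tf|x-x'|^\delta dt'\le Cr^{\delta/2}.$$
Therefore $|W-W'|\le Cz^{-1/2}+CK\sqrt z\,r^{\delta/2}$. The first term is at most $C\eta$, and the second tends to zero with $r$.
\end{proof}

By the superposition principle \cite[Theorem 8.2.1]{AGS}, a nonnegative solution of the continuity equation with velocity in $L^1_tL^\infty_x$ is the family of time marginals of a measure on trajectories. Since trajectories are unique, it is the image of its initial value under $X$. We apply this to $\rho$, and to the bounded solution with initial value $\mathbf 1_\Omega$, which is obtained by mollifying $u$ and using $\dive u\ge-Cf$. This gives
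\begin{equation}\label{push}
X(t)_\#(\rho_0\,da)=\rho(t)\,dx,\qquad\|g(X(t,\cdot))\|_q\le C\|g\|_q\quad(1\le q\le\infty).
\end{equation}
By approximation, $\ddt g(t,X)=Dg(t,X)$ for a.e.\ $a$ whenever $g$ is in $W^{1,1}$ in space-time, away from $t=0$.

\subsection{The difference of two solutions}
Let $(\rho_i,u_i,\theta_i)$, $i=1,2$, be solutions with the same data. We use a common $\delta$ and put $f=f_1+f_2$, $\tZ=\tZ_1+\tZ_2$. From now on $D$ and $D^*$ are formed with $u_2$, and $\tn\cdot$ with $\rho_2$. The dot in $\dot u_i,\dot\theta_i$ still refers to $u_i$. Set
\begin{gather*}
\varrho=\rho_2-\rho_1,\quad U=u_2-u_1,\quad\Theta=\theta_2-\theta_1,\quad\xi=X_2-X_1,\\
h=R\varrho\theta_1,\qquad V=\cL^{-1}\nabla h,\qquad w=U-V,
\end{gather*}
so that $P_2-P_1=h+R\rho_2\Theta$. The quantities to be estimated are
$$\Xi=t^{-\frac12}\big(\|\xi\|_\infty+[\rho_0\xi]_3\big),\qquad\cZ=\sqrt t\,\tn w+t\,\tn\Theta,\qquad\cM=\sup_{0<t\le\tau}\big(\Xi+\av\cZ\big),$$
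where $\tau\le T$. No constant below depends on $\tau$. We abbreviate
$$\cU=\cZ+t^\delta\Xi,\qquad\cR=t^\delta\cZ+\tZ\,\Xi,$$
and note that $\av\cR\le Ct^\delta\cM$ for $t\le\tau$.

Recall from \cite{Haj} that each $g\in W^{1,q}(\Omega)$, $q>1$, admits a function $g^\sharp$ such that, outside a null set,
\begin{equation}\label{haj}
|g(x)-g(y)|\le|x-y|\big(g^\sharp(x)+g^\sharp(y)\big),\qquad\|g^\sharp\|_q\le C\|\nabla g\|_q .
\end{equation}
With \eqref{push} and \eqref{ell1}, this gives
\begin{equation}\label{xit}
[\xi_t-U(X_2)]_q=[u_1(X_2)-u_1(X_1)]_q\lesssim t^{\delta-\frac12}\Xi,\qquad2\le q<6 .
\end{equation}
We write $[g]_{-1,n}=t^{-3/(2n)}\|g\|_{(W^{1,n'})^*}$. The Sobolev inequality shows that
\begin{equation}\label{prod}
[gg']_{-1,n}\le C\sqrt t\,[g]_3[g']_n,\qquad2\le n<\infty .
\end{equation}

\begin{proposition}\label{diff}
One has $\Xi+\cZ\lesssim t^\delta$; in particular $\cM<\infty$. Moreover, for $2\le n<6$, $g\in H_0^1$, $l\ge\frac12$, and $i=1,2$,
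\begin{gather}
[\varrho g]_{-1,n}\lesssim t\,\Xi\,[\nabla g]_2,\label{d1}\\
[V]_n+[V]_6\lesssim t^{\delta-\frac12}\Xi,\qquad t^{-\frac3{2n}}\|\cB h\|_{W^{1,n}}\lesssim t^{\delta-1}\Xi,\label{d2}\\
[\rho_i^lU]_n+[U]_6\lesssim t^{-\frac12}\cU,\label{d3}\\
[\sqrt{\rho_2}DV]_2\lesssim t^{-\frac32}\cR.\label{d4}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{ell1}, $\|\xi\|_\infty\lesssim t^{\delta+1/2}$. The time derivative of $u_i(X_i)$ has norm $\|\sqrt{\rho_i}\dot u_i\|\le Ct^{\delta-3/4}$ in $L^2(\rho_0da)$. So $u_i(X_i)$ has a limit in this space as $t\to0$, and the initial condition identifies the limit as $u_0$. Thus $\|\sqrt{\rho_0}\xi_t\|\le Ct^{\delta+1/4}$. Integration, interpolation, and \eqref{xit} give
\begin{equation}\label{first}
\Xi\lesssim t^\delta,\qquad[\sqrt{\rho_2}U]_2\lesssim t^{\delta-\frac12}.
\end{equation}

By \eqref{push}, $\int\varrho g\,dx=\int\rho_0(g(X_2)-g(X_1))\,da$. Hence \eqref{haj} yields
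\begin{equation}\label{neg}
\Big|\int_\Omega\varrho g\,dx\Big|\le C\|\rho_0\xi\|_q\|\nabla g\|_{q'},\qquad[\rho_0\xi]_q\lesssim\sqrt t\,\Xi,\qquad3\le q<\infty .
\end{equation}
If $\frac1n=\frac1q+\frac16$, then $\|\nabla(g\chi)\|_{q'}\le C\|\nabla g\|\|\chi\|_{W^{1,n'}}$, which proves \eqref{d1}. Taking $q=3$ in \eqref{neg} also gives $|\int\varrho|g|^2dx|\le Ct\,\Xi\|\nabla g\|^2$ for $g\in H_0^1$. Since $\Xi$ is bounded, the norms $\tn\cdot$ formed with $\rho_1$ and with $\rho_2$ are equivalent.

For smooth $\chi$ vanishing on $\partial\Omega$ we have
\begin{equation}\label{dual}
\int_\Omega V\cdot\cL\chi\,dx=-\int_\Omega h\dive\chi\,dx,
\end{equation}
so $[V]_n\le C[h]_{-1,n}$. For $n<6$ we apply \eqref{d1}. For $n=6$ we apply \eqref{neg} with $q=6$, using $\|\nabla(\theta_1\chi)\|_{6/5}\le C(\|\theta_1\|_\infty+\|\nabla\theta_1\|_3)\|\chi\|_{W^{1,6/5}}$. This proves the first part of \eqref{d2}. For the second, choose $n_1\in(n,6)$ and $\frac1q=\frac1n-\frac1{n_1}$. By Hardy's inequality,
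$$\|\nabla(\theta_1\chi)\|_{q'}\le C\|\nabla\theta_1\|_{n_1}\big(\|\chi\|_{n'}+\|d\nabla\chi\|_{n'}\big),$$
and we conclude by \eqref{B1} and \eqref{neg}.

Estimate \eqref{d3} follows from $U=w+V$, \eqref{rule}, \eqref{d2}, and the equivalence of norms. This equivalence also gives $\tn\Theta+[h]_2\lesssim t^{\delta-1}$. Since $\|\nabla V\|\le C\|h\|$, \eqref{first} and \eqref{d2} now imply $\cZ\lesssim t^\delta$.

It remains to prove \eqref{d4}. We use the two identities
\begin{align*}
u_2\cdot\nabla V&=u_2\dive V-\curl(u_2\times V)+O(|V||\nabla u_2|)\\
&=\curl V\times u_2+\nabla(u_2\cdot V)+O(|V||\nabla u_2|).
\end{align*}
Pair the first with $\nu\nabla\dive\chi$ and the second with $-\mu\curl\curl\chi$. The exact curl and the exact gradient drop out, because $u_2$ vanishes on $\partial\Omega$. Add the time derivative of \eqref{dual}, and recall that $\nu\dive V-h=\nu\dive\cB h$ and $\curl V=\curl\cB h$. The result is
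$$\int_\Omega DV\cdot\cL\chi\,dx=-(D^*h,\dive\chi)+\int_\Omega O\big(|u_2||\nabla\cB h|+|V||\nabla u_2|\big)|\nabla^2\chi|\,dx,$$
where, in the sense of distributions on $\mathbb R^3$,
$$D^*h=R\varrho\dot\theta_1+R\rho_2U\cdot\nabla\theta_1-\dive(P_1U).$$
Let $2\le n<3$ and $\frac1q=\frac1n-\frac16$, so that $3\le q<6$. By duality, \eqref{prod}, and \eqref{d1}--\eqref{d3},
\begin{align*}
[DV]_n\le C\big(&[\varrho\dot\theta_1]_{-1,n}+\sqrt t[\rho_2U]_3[\nabla\theta_1]_n+[P_1]_q[U]_6\\
&+\|u_2\|_\infty[\nabla\cB h]_n+[V]_6[\nabla u_2]_q\big)\lesssim t^{-\frac32}\cR .
\end{align*}
This implies \eqref{d4}.
\end{proof}

\begin{proposition}\label{energy}
For $t\le\tau$, one has $\av\cU+t^{-\frac14}\|\sqrt{\rho_2}U\|\lesssim t^\delta\cM$.
\end{proposition}

\begin{proof}
Away from $t=0$, the derivatives $\Theta_t$ and $w_t$ belong to $L^2_tL^n_x$ for $n<3$, by Proposition \ref{ell} and the preceding proof. This justifies the energy identities below.

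\textbf{Step 1. The temperature.} We have
$$c_v\rho_2D\Theta-\kappa\Delta\Theta=g_1:=H_2-H_1-c_v\big(\rho_2U\cdot\nabla\theta_1+\varrho\dot\theta_1\big).$$
Let $G_i=\dive b_i=\dive u_i-P_i/\nu$. Since $\mathbb S_1:\nabla u_2=\mathbb S_2:\nabla u_1$ and $\dive\bT_i=\rho_i\dot u_i$,
\begin{align*}
H_2-H_1&=(\bT_1+\bT_2):\nabla U+P_1G_2-P_2G_1\\
&=\sum_{i=1}^2\big(\dive(\bT_iU)-\rho_i\dot u_i\cdot U\big)+P_1(G_2-G_1)-R\rho_2\Theta G_1-R\varrho\theta_1G_1 .
\end{align*}
Here $G_2-G_1=\dive w+\dive\cB h-R\rho_2\Theta/\nu$. Propositions \ref{ell} and \ref{diff} give
\begin{gather*}
\|U\|_6+\|G_2-G_1\|+\|\rho_2\Theta\|\lesssim t^{-\frac14}\cU,\qquad\|\rho_i^lU\|_3\lesssim\cU,\\
\|\cG_i\|_3\lesssim t^{\delta-\frac12},\qquad\|\nabla\dot\theta_1\|+\|\nabla(\theta_1G_1)\|\lesssim t^{-\frac74}\tZ .
\end{gather*}
Therefore, by \eqref{prod} and \eqref{d1},
\begin{align*}
\|g_1\|_{H^{-1}}\lesssim{}&\sum_i\big(\|\cG_i\|_3\|U\|_6+\|\sqrt{\rho_i}\dot u_i\|\|\sqrt{\rho_i}U\|_3\big)+\|\cG_1\|_3\big(\|G_2-G_1\|+\|\rho_2\Theta\|\big)\\
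&+\|\rho_2U\|_3\|\nabla\theta_1\|+t\,\Xi\big(\|\nabla\dot\theta_1\|+\|\nabla(\theta_1G_1)\|\big)\lesssim t^{-\frac34}\cR .
\end{align*}
The distribution $g_2=g_1-c_v\dive(\rho_2\Theta u_2)$ obeys the same bound, and $c_v(\rho_2\Theta)_t-\kappa\Delta\Theta=g_2$. In particular, $\rho_2\Theta$ has a limit in $H^{-1}$ as $t\to0$. This limit is zero, by the initial condition, \eqref{d1}, and the identity $\rho_2\Theta=\rho_2\theta_2-\rho_1\theta_1-\varrho\theta_1$. Testing with $\psi=(-\Delta)^{-1}(\rho_2\Theta)$ gives
$$\frac{c_v}2\ddt\|\nabla\psi\|^2+\kappa\|\sqrt{\rho_2}\Theta\|^2\le\|g_2\|_{H^{-1}}\|\nabla\psi\|,$$
and hence
$$\int_0^t\|\sqrt{\rho_2}\Theta\|^2\le C\Big(\int_0^t\|g_2\|_{H^{-1}}\Big)^2\lesssim t^{2\delta+\frac12}\cM^2 .$$
Now apply \eqref{ode} to $\ddt\|\sqrt{\rho_2}\Theta\|^2+c\|\nabla\Theta\|^2\le C\|g_1\|_{H^{-1}}^2$. We obtain $\int_{t/2}^t\|\nabla\Theta\|^2\lesssim t^{2\delta-1/2}\cM^2$, and so
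\begin{equation}\label{Th}
\av{t\tn\Theta}\lesssim t^\delta\cM .
\end{equation}

\textbf{Step 2. The velocity.} Since $\cL V=\nabla h$,
$$\rho_2Dw-\cL w=-\rho_2DV+g_3,\qquad g_3=-\rho_2U\cdot\nabla u_1-\varrho\dot u_1-R\nabla(\rho_2\Theta).$$
By Proposition \ref{diff} and \eqref{prod},
$$\|\sqrt{\rho_2}DV\|\lesssim t^{-\frac34}\cR,\qquad\|g_3\|_{H^{-1}}\lesssim t^{-\frac14}\big(\cR+t\tn\Theta\big),$$
and $\|\sqrt{\rho_2}w\|\to0$ as $t\to0$. Testing with $w$ and using \eqref{Th},
$$\|\sqrt{\rho_2}w\|^2+\int_0^t\|\nabla w\|^2\le C\Big(\int_0^t\|\sqrt{\rho_2}DV\|\Big)^2+C\int_0^t\|g_3\|_{H^{-1}}^2\lesssim t^{2\delta+\frac12}\cM^2 .$$
Together with \eqref{Th} and \eqref{d2}, this proves the proposition.
\end{proof}

We next isolate the singular part of $\xi_t$. Put
$$\phi=\cL^{-1}(\rho_2U),\qquad\tilde\xi=\xi-\phi(X_2),\qquad d\mathfrak m(c)=\min_{i=1,2}\vt_i(X_i(c))\,\rho_0(c)\,dc .$$
Let $m_i$ be the density of $X_{i\#}\mathfrak m$, and let $e_i=\rho_i\vt_i-m_i$. Note that $0\le m_i\le\rho_i\vt_i$. Define
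$$I(a)=\int_\Omega\big[k(X_2(a)-X_2(c))-k(X_1(a)-X_1(c))\big]\,d\mathfrak m(c).$$

\begin{proposition}\label{source}
There is a vector field $\zeta$ such that, for every $a\in\overline\Omega$,
\begin{equation}\label{xieq}
\tilde\xi_t=I+(k*e_2)(X_2)-(k*e_1)(X_1)+b_1(X_2)-b_1(X_1)+\zeta(X_2).
\end{equation}
For $t\le\tau$, one has $\|\phi\|_{W^{1,q_1}}+\int_0^t\Sigma\lesssim t^{\delta+\frac14}\cM$, where
$$\Sigma=\|\zeta\|_{W^{1,q_1}}+\|(e_1,e_2)\|_{q_1}+\|\xi\|_\infty\|b_1\|_{W^{2,q_1}}+f\|\phi\|_{W^{1,q_1}}.$$
\end{proposition}

\begin{proof}
We have $\rho_2\dot u_2-\rho_1\dot u_1=D^*\cL\phi+\rho_2U\cdot\nabla u_1+\varrho\dot u_1$. Both $\phi_t$ and $u_2\cdot\nabla\phi$ belong to $H_0^1$ for a.e.\ $t$. So \eqref{comm} gives $b_2-b_1=D\phi+\zeta$, with
$$\zeta=\cL^{-1}\big(\dive O(|\nabla u_2||\nabla\phi|)+\rho_2U\cdot\nabla u_1+\varrho\dot u_1\big)+\cB h+R\,\cB(\rho_2\Theta).$$
Now \eqref{xieq} follows from \eqref{dec} for a.e.\ $a$. Its time-integrated form extends to all $a$ by continuity, in view of the bounds below.

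Since $q_1<6$, we have $\|\phi\|_{W^{1,q_1}}\le C\|\sqrt{\rho_2}U\|$, which is controlled by Proposition \ref{energy}. By the Sobolev and Morrey inequalities, $\|\nabla\phi\|_\infty\le C\sqrt t([\rho_2U]_2+[\rho_2U]_4)\lesssim\cU$. Therefore \eqref{prod}, \eqref{d1}--\eqref{d3} with $n=q_1$, and Proposition \ref{ell} give
$$\|\zeta\|_{W^{1,q_1}}+\|\xi\|_\infty\|b_1\|_{W^{2,q_1}}\lesssim t^{\frac3{2q_1}-1}(\cU+\cR)\le t^{-\frac34}(\cU+\cR).$$
Finally, $0\le e_i\le\rho_i\,|\vt_2(X_2)-\vt_1(X_1)|\circ X_i^{-1}$. For $n\in(q_1,6)$, the H\"older inequality, \eqref{push}, and \eqref{haj} yield
$$\|e_i\|_{q_1}\le C\|\theta_2(X_2)-\theta_1(X_1)\|_n\le C\|\Theta\|_6+C\|\xi\|_\infty\|\nabla\theta_1\|_n\lesssim t^{-\frac34}\cU .$$
We integrate in time, using Proposition \ref{energy} and $f\in L^1(0,T)$.
\end{proof}

The term $I$ is handled by the following lemma, proved in the Appendix. At a fixed time, let
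$$r(a,c)=\max_{i=1,2}|X_i(a)-X_i(c)|.$$

\begin{lemma}\label{two}
Let $a\ne a'$ and $r=r(a,a')$. Put $o(\ell)=\Gamma\max\{(\ell/r)^{1/4},(\ell/r)^{1/2}\}$, where $\Gamma\geq0$. Suppose that $|\xi(\bar a)-\xi(c)|\le o(r(\bar a,c))$ for $\bar a\in\{a,a'\}$ and all $c$. Then
$$|I(a')-I(a)|\le\big|S_r[m_1](X_1(a))\big|\,|\xi(a')-\xi(a)|+C\,\Gamma\sum_{i=1}^2A_r[m_i](X_i(a)),$$
where $C$ depends only on $\beta$.
\end{lemma}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
(i) \textbf{Existence.} This is Proposition \ref{exist}.

(ii) \textbf{Uniqueness.} We keep the notation of the previous subsection.

\textbf{Step 1. A weighted H\"older norm.} Let $C_*$ be a constant to be fixed below, and let $\eta=\beta/(2C_*)$. Let $W_i(t,a,r)$ be the weight given by Proposition \ref{weight} for the trajectory $X_i(\cdot,a)$. Define
$$\omega(t,a,r)=r^{\gamma-\beta}e^{C_*(W_1+W_2)},\qquad N(t)=\sup_{a\ne a'}\frac{|\tilde\xi(a')-\tilde\xi(a)|}{\omega(t,a,r(a,a'))}.$$
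By Proposition \ref{weight},
\begin{gather}
\tfrac14\le\gamma-2\beta\le r\partial_r\log\omega\le\gamma\le\tfrac12,\qquad r^{\gamma-\beta}\le\omega\le C_\eta r^{\gamma-2\beta},\label{om1}\\
\omega(t,a',r)\le2\omega(t,a,r)\qquad\text{if }r=r(a,a')\le r_\eta.\label{om2}
\end{gather}
Since $|\xi(a')-\xi(a)|\le2\min\{\|\xi\|_\infty,r(a,a')\}$ and $W^{1,q_1}\subset C^\gamma$, we have
$$N\le2\|\xi\|_\infty^{1-\gamma+\beta}+C\|\phi\|_{W^{1,q_1}}.$$
So $N^*(t)=\sup_{(0,t]}N$ is finite and tends to zero with $t$.

\textbf{Step 2. A linear differential inequality.} Fix $a\ne a'$. Write $r=r(a,a')$, $\omega=\omega(t,a,r)$, $\omega'=\omega(t,a',r)$, and $\Lambda=\sum_i\Lambda_i(t,X_i(a),r)$. By \eqref{om1}, Lemma \ref{two} applies with
$$\Gamma=N(\omega+\omega')+C\|\phi\|_{W^{1,q_1}}r^\gamma.$$
We have $A_r[m_i]\le A_r[\rho_i\vt_i]$, $\ |S_r[e_1]|\le Cr^{\gamma-1}\|e_1\|_{q_1}$, and $|\xi(a')-\xi(a)|\le\min\{2r,\Gamma\}$. Therefore
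$$|I(a')-I(a)|\le C\Lambda\Gamma+C\Sigma r^\gamma.$$
The other terms in \eqref{xieq} obey the same bound. Indeed, $k*e_i$ and $\zeta$ have $C^\gamma$ norms at most $C\Sigma$. After extending $b_1$ to $\mathbb R^3$, we can write
$$b_1(X_2)-b_1(X_1)=\int_0^1(\xi\cdot\nabla b_1)(X_1+\varsigma\xi)\,d\varsigma,$$
and the increment of this expression between $a$ and $a'$ is at most $Cf\Gamma+C\|\xi\|_\infty\|b_1\|_{W^{2,q_1}}r^\gamma$. Since $\Lambda\le Cfr^{-\beta}$ by \eqref{Lam}, we conclude that
\begin{equation}\label{incr}
\ddt|\tilde\xi(a')-\tilde\xi(a)|\le C_5\Lambda N(\omega+\omega')+C\Sigma r^{\gamma-\beta},
\end{equation}
where $C_5$ is independent of $C_*$ and $\eta$. On the other hand, $|\dot r|\le C_0\Lambda r$ by \eqref{lip}. So Proposition \ref{weight}(i) and \eqref{om1} give, as in \eqref{chain},
$$\ddt\log\omega\ge(C_*-C_0)\Lambda .$$
We now fix $C_*=C_0+6C_5$. For $r\le r_\eta$ we use \eqref{om2} in \eqref{incr}. For $r>r_\eta$ we have $\Lambda(1+\omega'/\omega)\le Cf$. In both cases the ratio $Q=|\tilde\xi(a')-\tilde\xi(a)|/\omega$ satisfies
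$$\dot Q\le6C_5\Lambda\big(\tfrac12N-Q\big)+C(fN+\Sigma).$$
On $(0,t]$, the first term on the right is nonpositive whenever $Q\ge\frac12N^*(t)$. Since $Q(0+)=0$, it follows that
$$\sup_{(0,t]}Q\le\frac12N^*(t)+C\int_0^t(fN^*+\Sigma)\,dt'.$$
Take the supremum over $a,a'$. The Gr\"onwall inequality and Proposition \ref{source} give
\begin{equation}\label{Nb}
N^*(t)\le C\int_0^t\Sigma\,dt'\lesssim t^{\delta+\frac14}\cM,\qquad t\le\tau .
\end{equation}

\textbf{Step 3. Closing the estimates.} By \eqref{Nb}, \eqref{om1}, \eqref{holder}, and the bound for $\phi$,
$$|\xi(a')-\xi(a)|\lesssim t^{\delta+\frac14}\cM\,|a-a'|^{\frac12-4\beta}.$$
By the H\"older inequality, \eqref{xit}, \eqref{d3}, and Proposition \ref{energy}, the average of $|\xi(t)|$ over $\Omega\cap B(a,\sqrt t)$ is at most
$$C\int_0^t\Big(t^{-\frac14}\|U\|_6+t^{-\frac12}\|\xi_t-U(X_2)\|_3\Big)dt'\lesssim t^{\delta+\frac12}\cM .$$
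Combining the last two estimates, $\|\xi\|_\infty\lesssim t^{\delta-2\beta+1/2}\cM$. Next, \eqref{rule} for $\rho_0$, together with \eqref{push}, \eqref{xit}, and \eqref{d3}, gives $\|\rho_0\xi_t\|_3\lesssim\cU$. Hence $\|\rho_0\xi\|_3\lesssim t^{1+\delta}\cM$. We have shown that $\Xi\lesssim t^{\delta-2\beta}\cM$. With Proposition \ref{energy} and $\beta=\delta/8$, this yields
$$\cM\le C\tau^{\delta/2}\cM .$$
Since $\cM$ is finite, $\cM=0$ for small $\tau$. Thus $X_1=X_2$ on $[0,\tau]$, so $\rho_1=\rho_2$ and $V=0$. As $w=0$ and $\Theta=0$, the solutions coincide on $[0,\tau]$.

Finally, suppose they coincide on $[0,t_*]$, with $0<t_*<T$. After shifting time by $t_*$, they satisfy Definition \ref{def} with $\delta=\frac14$ and have the same data. By \eqref{ell3}, $\rho(t_*)$ satisfies \eqref{tail}. Hence they coincide slightly beyond $t_*$. By continuity in time, they coincide on the whole interval; for $T>1$ we repeat this on successive intervals of length at most one.
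\end{proof}

\section{Appendix}

\begin{proof}[\textbf{Proof of Lemma \ref{wall}}]
Let $B$ be a ball containing $\overline\Omega$, and let $\Omega'=B\setminus\overline\Omega$. The field $v=k*g$ belongs to $W^{1,q}(B)$ and satisfies $\cL v=\nu\nabla g$. So $\cB g$ solves the homogeneous Lam\'e system in $\Omega$ with boundary value $-v/\nu$, and this trace may be taken from $\Omega'$. The trace theorem and elliptic regularity give
$$\|\cB g\|_{W^{j,q}(\Omega)}\le C\|v\|_{W^{j,q}(\Omega')},\qquad j=1,2.$$
For $\varphi$ defined on $\Omega'$ and $y\in\Omega$, set
$$\mathcal K\varphi(y)=\int_{\Omega'}\frac{d(y)}{|x-y|^4}\,\varphi(x)\,dx.$$
Since $|x-y|\ge d(y)$, the function $|\mathcal K\varphi|$ is bounded by a multiple of the Hardy--Littlewood maximal function of $\varphi$. Thus $\mathcal K:L^{q'}(\Omega')\to L^{q'}(\Omega)$ is bounded. On $\Omega'$ we have $|\nabla^jv|\le C\mathcal K^*(|g|/d)$ for $j\le2$, which proves \eqref{B2}.

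For $j\le1$ and $\varphi\in C_c^\infty(\Omega')$, we have
$$\int_{\Omega'}\nabla^jv\cdot\varphi\,dx=\int_\Omega g\chi\,dy,\qquad\chi(y)=\int_{\Omega'}\nabla^jk(x-y)\cdot\varphi(x)\,dx.$$
The Calder\'on--Zygmund theorem gives $\|\chi\|_{q'}\le C\|\varphi\|_{L^{q'}(\Omega')}$, and $d|\nabla\chi|\le C\mathcal K|\varphi|$. This proves \eqref{B1}.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{two}}]
Write $x_i=X_i(a)$, $y_i=X_i(c)$, $v_i=X_i(a')-x_i$, and $v=v_2-v_1=\xi(a')-\xi(a)$. Then $|v_i|\le r$ and $|v|\le\min\{2r,\Gamma\}$. Put $A=\sum_iA_r[m_i](x_i)$ and $A(\ell)=\max\{1,(r/\ell)^\beta\}A$. For $\ell=2^jr$, $j\in\mathbb Z$, consider the shell
$$\mathcal S_\ell=\{c:\ \ell/2<r(a,c)\le\ell\}.$$
On $\mathcal S_\ell$ we have $y_i\in B(x_i,\ell)$, so $\mathfrak m(\mathcal S_\ell)\le C\ell^3A(\ell)$ by \eqref{Aprop}. Call $\ell$ \emph{good} if $o(\ell)\le\ell/8$. If $\ell$ is good and $c\in\mathcal S_\ell$, the segment from $x_1-y_1$ to $x_2-y_2$ has length at most $o(\ell)$ and stays at distance at least $3\ell/8$ from the origin.

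\emph{The near part.} We claim that
$$\int_{\mathcal S_\ell}|k(x_2-y_2)-k(x_1-y_1)|\,d\mathfrak m\le CA(\ell)o(\ell).$$
For good $\ell$ this follows from the mean value theorem. Otherwise, the H\"older inequality bounds the integral of each kernel by $C\ell A(\ell)$, and $\ell<8o(\ell)$. Since $\beta<\frac14$, the sum over $\ell\le16r$ is at most $CA\Gamma$. By \eqref{Aprop}, the same estimate holds with $a'$ in place of $a$. So the region $\{r(a,c)\le8r\}$, which lies in $\{r(a',c)\le16r\}$, contributes at most $CA\Gamma$ to each of $I(a)$ and $I(a')$.

\emph{The far part.} Let $\ell\ge16r$, and put
$$J_i=k(x_i+v_i-y_i)-k(x_i-y_i),\qquad J=J_2-J_1-\mathbf 1_{\{|x_1-y_1|>r\}}\nabla k(x_1-y_1)v .$$
If $\ell$ is good, the indicator equals one on $\mathcal S_\ell$, and
\begin{align*}
J=\int_0^1\Big\{&\big[\nabla k(x_2-y_2+\varsigma v_2)-\nabla k(x_1-y_1+\varsigma v_1)\big]v_2\\
&+\big[\nabla k(x_1-y_1+\varsigma v_1)-\nabla k(x_1-y_1)\big]v\Big\}\,d\varsigma .
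\end{align*}
Hence $|J|\le Cr\ell^{-4}o(\ell)$. If $\ell$ is not good, we estimate the three terms of $J$ separately. As a function of $y_1$ or $y_2$, each has norm at most $Cr^{1-\beta}$ in $L^{(3/\beta)'}(\mathbb R^3)$. So its integral over $\mathcal S_\ell$ is at most $Cr^{1-\beta}\ell^\beta A$, and again $\ell<8o(\ell)$. In both cases,
$$\int_{\mathcal S_\ell}|J|\,d\mathfrak m\le CA\,o(\ell)\Big(\frac r\ell\Big)^{1-\beta}=CA\Gamma\Big(\frac r\ell\Big)^{\frac12-\beta},$$
and the sum over $\ell\ge16r$ is at most $CA\Gamma$.

Finally, the integral of $\mathbf 1_{\{|x_1-y_1|>r\}}\nabla k(x_1-y_1)$ over $\{r(a,c)>8r\}$ differs from $S_r[m_1](x_1)$ by at most $Cr^{-3}\mathfrak m(\{r(a,c)\le8r\})\le CA$. Since $|v|\le\Gamma$, the lemma follows.
\end{proof}

\end{document}
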